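# Quiver Gauge Theory on Threebranes at Calabi-Yau Cones with a Flavor Symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract**

The gauge theory dual to string theory on $AdS_5\times X_5$ is known when the cone over $X_5$ is the conifold, and more generally when it is toric. We treat every Sasaki-Einstein manifold $X_5$ with a continuous flavor symmetry. We prove that its cone is described by a quiver, in the sense of noncommutative crepant resolutions, if and only if it has a projective crepant resolution. We construct the gauge theory and show that its central charge and baryonic symmetries agree with supergravity. The main step is a proof that, in dimension three, the existence of a quiver is inherited by every projective crepant partial resolution.

## 1. Introduction

Klebanov and Witten [1] extended the AdS/CFT correspondence [2] to $AdS_5\times T^{1,1}$ by finding the gauge theory of $N$ threebranes at the conifold. It has gauge group $SU(N)\times SU(N)$, four bifundamental fields and a quartic superpotential. The same problem can be posed for the cone over any Sasaki-Einstein five-manifold $X_5$ [3]. In its modern form, it asks for a noncommutative crepant resolution (NCCR) of the cone, an algebra from which the quiver and superpotential are read off [4, 5].

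The problem has been solved for orbifolds of $\mathbf C^3$ [6], for toric cones [7, 8, 9], for cones over del Pezzo surfaces [5, 10], and for singularities with a small resolution [11, 12, 13]. Further examples come from relevant deformations of toric theories [14], from total spaces of vector bundles, and from finite quotients [15]. Meanwhile, K-stability has produced many Sasaki-Einstein metrics whose isometry group has rank two [16, 17]. Fazzi and Tomasiello [18] examined hypersurfaces of this kind case by case, and found quivers for some and none for others. To our knowledge, no general criterion or construction has been given in rank two.

Here we give both. We assume only that $X_5$ has one $U(1)$ flavor symmetry besides its R-symmetry. This covers all irregular Sasaki-Einstein five-manifolds. The quotient of the cone by the complexified flavor symmetry turns out to be a Du Val surface, and the fixed curves of the symmetry define a curve $\Delta$ on its minimal resolution. We prove that the following are equivalent:

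- **(a)** The cone has an NCCR.
- **(b)** The cone has a projective crepant resolution.
- **(c)** Every irreducible component of $\Delta$ is smooth.

When they hold, we obtain a quiver gauge theory with a polynomial superpotential. Its gauge anomalies cancel, and it has an anomaly-free R-symmetry that locally maximizes $a$, with $a=c=\pi^3N^2/4\,\mathrm{Vol}(X_5)$ at large $N$. It has $b_2(X_5)$ anomaly-free baryonic symmetries. These statements are proved. The existence of the infrared fixed point and its equivalence with string theory remain conjectures, as they do for the conifold.

We reach the theory by Higgsing that of a larger singularity, an idea of Morrison and Plesser [3]. It was made rigorous for toric singularities in [8, 9] by combinatorial methods. We prove it for all threefolds, using a maximization principle for sheaves. This principle is related to Langton's elementary modifications and to the optimal extensions of Chen and Sun [19].

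We also work out one non-toric case in full. It is an $SU(N)^5\times SU(2N)^2$ theory for a free $\mathbf Z_5$ quotient of the Sasaki-Einstein five-sphere found by Li and Sun [20].

## 2. Calabi-Yau Cones with a Flavor Symmetry

Let $X_5$ be a compact Sasaki-Einstein manifold whose cone has a parallel holomorphic three-form $\Omega$. With its apex included, the cone is a normal affine variety $Y=\mathrm{Spec}\,S$ with Gorenstein canonical singularities [16, 21]. Thus $\Omega$ acquires no pole on any resolution, and the singularities are rational. A birational morphism from a normal variety is *crepant* if $\Omega$ acquires no zero either. Resolutions will always be projective.

Let $T$ be the complexification of a maximal torus of holomorphic isometries. The Reeb vector $\xi$ generates a subgroup of $T$ and gives positive charge to every nonconstant homogeneous function. We normalize it so that $\Omega$ has charge 2. Our assumption is that $\dim T\ge2$. We can then fix a subgroup $G\cong\mathbf C^*$ of $T$ that preserves $\Omega$.

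*Quivers And Algebras*

An NCCR of a normal Gorenstein threefold $\mathrm{Spec}\,S$ is an algebra $A=\mathrm{End}_S(M)$, with $M$ a nonzero reflexive module, such that $A$ is Cohen-Macaulay over $S$ and has finite global dimension [5]. The indecomposable summands of $M$ are the nodes of the quiver, and the irreducible maps between them are the chiral fields. We will use three known facts.

First, a threefold with an NCCR has a crepant resolution [5, Theorem 6.3.1]. So (a) implies (b).

Second, at a smooth point, a reflexive module with Cohen-Macaulay endomorphism ring is free [22].

Third, suppose $g_1,\dots,g_k\in\mathbf C[[x,y]]$ define smooth curves, not necessarily distinct. Then the sum of the ideals
$$(u,\;g_1\cdots g_j),\qquad j=0,\dots,k-1, \tag{1}$$
gives an NCCR of $uv=g_1\cdots g_k$ [13, Theorem 5.1]. For $uv=xy$ this is the theory of [1].

*The Quotient Surface*

Choose a rational function $t$ on $Y$ that is homogeneous under $T$ and has $G$-charge one. The function field of $Y$ is $\mathbb K(t)$, where $\mathbb K$ is the field of $G$-invariants. We can write
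$$\Omega=\frac{dt}{t}\wedge\omega$$
with $\omega$ a rational two-form of $\mathbb K$.

A $G$-invariant prime divisor on a birational model of $Y$ has a valuation of the form
$$\nu\Big(\sum_n f_nt^n\Big)=\min_n\,(m\,\mathrm{ord}_Ef_n+nb).$$
Here $E$ is a curve on some model of $\mathbb K$, and $m\ge0$ and $b$ are coprime integers. If $y$ is a local equation for $E$ and $x$ a coordinate along it, this is the toric divisor of weight $(m,b)$ in the variables $(y,t)$. The form $dt/t\wedge dy/y\wedge dx$ has a simple pole along it, so
$$\nu(\Omega)=m\,(\mathrm{ord}_E\,\omega+1)-1. \tag{2}$$
Hence $\nu(\Omega)=0$ exactly when $m=1$ and $\mathrm{ord}_E\,\omega=0$. We call such a divisor $\nu_{E,b}$.

If all $G$-charges in $S$ had one sign, a valuation with $m=0$ would have a center on $Y$. By (2), $\Omega$ would have a pole along it, which is impossible. So both signs occur, and the quotient $Z=\mathrm{Spec}\,S^G$ is a normal surface with function field $\mathbb K$.

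Every curve of $Z$ is dominated by an invariant divisor of $Y$. So (2) shows that $\omega$ has no zeros or poles on $Z$. A reductive quotient of a rational singularity is rational [23], and therefore $Z$ is smooth or Du Val. Let $\Sigma\to Z$ be its minimal resolution. The curves over $Z$ with $\mathrm{ord}_E\,\omega=0$ are precisely the curves on $\Sigma$. Thus every invariant divisor of $Y$ is $\nu_{E,b}$ for some $E\subset\Sigma$.

For a noncompact curve $E\subset\Sigma$, let $b_-(E)\le b_+(E)$ be the smallest and largest $b$ for which $\nu_{E,b}$ is a divisor of $Y$. Both vanish except on finitely many $T$-invariant curves. Over the generic point of $E$, the ring $S$ is generated by $u=y^{-b_-}t$ and $v=y^{b_+}t^{-1}$, with
$$uv=y^{\,b_+-b_-}.$$
So a curve of $G$-fixed points lies over $E$ exactly when $b_+>b_-$. We define $\Delta\subset\Sigma$ to be the union of these $E$.

*An Obstruction*

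Let us show that (b) implies (c). Suppose $\tilde Y\to Y$ is a crepant resolution. The connected group $G$ acts on $\tilde Y$ in codimension one and preserves the numerical class of an ample divisor, so it acts regularly.

Let $E$ be a component of $\Delta$. Each fiber of $\tilde Y$ over a fixed point contains a fixed point. Hence some component $\Gamma$ of the fixed locus of $\tilde Y$ dominates $E$. Since $G$ acts effectively and preserves $\Omega$, its tangent weights along $\Gamma$ are $(1,-1,0)$.

Take a point of $\Gamma$, with local coordinates $(u,v,x)$ of these weights. Let $Z'$ be the quotient by $G$ of an invariant affine neighborhood. Near the image point, $Z'$ is smooth with coordinates $(uv,x)$, the form $\omega$ is nonzero, and $\Gamma$ is the smooth curve $uv=0$.

The birational map $Z'\dashrightarrow\Sigma$ is regular at this point. Indeed, $\omega$ vanishes on every curve obtained by blowing up the point, so all such curves are contracted in $\Sigma$. The map preserves $\omega$, so it is étale, and being birational it is a local isomorphism. Thus $\Gamma$ maps to smooth points of $E$. Since $\Gamma$ is proper over $Z$, it maps onto $E$, and $E$ is smooth.

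Condition (c) can fail in only one way. If $\dim T=3$, then $\Delta$ consists of toric curves, which are smooth. If $\dim T=2$, its components are orbit closures of $T/G\cong\mathbf C^*$. Such a curve can be singular only at a fixed point with coprime weights $p,q\ge2$, where it has a cusp $x^q=y^p$. The character of $\Omega$ is then $p+q\ge5$ times a primitive character of $T$.

*Description As A Partial Resolution*

We now place $Y$ inside a partial resolution of a more tractable singularity. Choose an effective divisor $\Theta$, supported on all the compact curves of $\Sigma$, with $-\Theta$ ample. For compact $E$, define $b_\pm(E)=\pm\,\mathrm{mult}_E\Theta$. Summing over all curves, put
$$D_+=\sum_E b_-(E)\,E,\qquad D_-=-\sum_E b_+(E)\,E,\qquad D=-D_+-D_-.$$
The divisor $D$ is effective, and is supported on $\Delta$ and the compact curves. Replace $\Theta$ by a large multiple. Then $\mathcal O(D_\pm)$ are globally generated, and every divisor $\nu_{E,b}$ of $Y$ satisfies
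$$b_-(E)\le b\le b_+(E). \tag{3}$$

Consider the threefold
$$U=\mathrm{Spec}_\Sigma\Big(\bigoplus_{n\ge0}\mathcal O(nD_+)\,t^n\oplus\bigoplus_{n>0}\mathcal O(nD_-)\,t^{-n}\Big).$$
Locally over $\Sigma$ it is $uv=g$, with $g$ an equation for $D$. So it has Gorenstein canonical singularities, and $\Omega=du/u\wedge\omega$ generates its canonical sheaf.

Sections of $\mathcal O(D_\pm)$ embed $U$ as a closed subvariety of the product of $\Sigma$ with an affine space. Hence $S^+=H^0(U,\mathcal O)$ is finitely generated, and
$$U\longrightarrow Y^+=\mathrm{Spec}\,S^+ \tag{4}$$
is projective and birational, with fibers of dimension at most one. It is crepant, so $Y^+$ is also Gorenstein and canonical. By (3), each $G$-homogeneous element of $S^+$ is regular along every divisor of $Y$. Thus $S^+\subset S$.

Take a $\mathbf Q$-factorial terminalization of $Y^+$. Every divisor over $Y^+$ along which $\Omega$ has order zero appears on it, including all divisors of $Y$. Choose homogeneous generators $x_l$ of $S$. Let $J$ be the smallest effective divisor on the terminalization with $\mathrm{div}\,x_l+J\ge0$ for all $l$. No divisor of $Y$ occurs in $J$, so $\bigcup_kH^0(kJ)=S$.

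For a klt pair that is projective and birational over a base, the log canonical model exists [24]. Applied to a small multiple of $J$, this shows that
$$f:\;Y'=\mathrm{Proj}\bigoplus_{k\ge0}H^0(kJ)\longrightarrow Y^+ \tag{5}$$
is a normal projective model whose divisors all appear on the terminalization. So $f$ is crepant. It is $T$-equivariant, and the open set on which the section $1\in H^0(J)$ does not vanish is $Y$.

## 3. Construction of the Gauge Theory

Assume (c). We first construct an NCCR of $Y^+$, by gluing the local solutions (1) along the fibers of (4). The gluing uses universal extensions, as Hille and Perling did for rational surfaces [25].

Write $D=E_1+\dots+E_k$, repeating components according to multiplicity. Each $E_i$ is smooth. For $0\le j<k$, let $\mathcal I_j\subset\mathcal O_U$ be the ideal generated by $\mathcal O(D_+)t$ and $\mathcal O(-E_1-\dots-E_j)$. At points with $u=v=0$ these are the ideals (1), up to repetition. Elsewhere $U$ is smooth and they are invertible. So $\bigoplus\mathcal I_j$ gives an NCCR at every point of $U$.

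Let $L$ be an equivariant, ample, globally generated line bundle on $U$. Coherent sheaves on $U$ have no cohomology above degree one. Rationality gives $H^1(\mathcal O_U)=0$, and hence $H^1(L)=0$. Choose integers $n_0\ll n_1\ll\dots\ll n_{k-1}$, and let $\mathcal G_1,\dots,\mathcal G_{2k}$ be the list
$$\mathcal I_0\otimes L^{n_0},\quad\mathcal I_0\otimes L^{n_0+1},\quad\mathcal I_1\otimes L^{n_1},\quad\mathcal I_1\otimes L^{n_1+1},\quad\dots$$
Then
$$H^1(\mathcal Hom(\mathcal G_a,\mathcal G_b))=0\qquad\text{for }a\le b. \tag{6}$$
For two terms with the same $\mathcal I_j$ the sheaf is $\mathcal O$ or $L$. For the others, (6) is Serre vanishing.

We remove the remaining $H^1$ groups inductively, starting from $\mathcal T=\mathcal G_1$. Suppose $\mathcal T$ is an iterated, locally split extension of copies of $\mathcal G_1,\dots,\mathcal G_{b-1}$, with $H^1(\mathcal End\,\mathcal T)=0$. Homogeneous generators of the $S^+$-module $H^1(\mathcal Hom(\mathcal G_b,\mathcal T))$ define a locally split extension
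$$0\to\mathcal T^{\oplus m}\to\mathcal G'\to\mathcal G_b\to0. \tag{7}$$
By this choice the connecting map is surjective, so $H^1(\mathcal Hom(\mathcal G',\mathcal T))=0$. By (6), $H^1$ also vanishes for $\mathcal Hom(\mathcal T,\mathcal G_b)$ and $\mathcal Hom(\mathcal G',\mathcal G_b)$. Applying (7) in the second argument gives the same for $\mathcal Hom(\mathcal T,\mathcal G')$ and $\mathcal End\,\mathcal G'$. We replace $\mathcal T$ by $\mathcal T\oplus\mathcal G'$ and continue.

At the end, $\mathcal B=\mathcal End\,\mathcal T$ is an NCCR at each point of $U$ and has no higher cohomology. Put $A^+=H^0(\mathcal B)$. The trace pairing identifies $\mathcal B$ with $R\mathcal Hom(\mathcal B,\mathcal O_U)$, so Grothendieck duality gives $R\mathrm{Hom}(A^+,S^+)=A^+$. Hence $A^+$ is Cohen-Macaulay. It agrees in codimension one with $\mathrm{End}(M^+)$, where $M^+=H^0(\mathcal T)^{\vee\vee}$. Both are reflexive, so they are equal.

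To bound the global dimension, we first show that a coherent right $\mathcal B$-module $\mathcal F$ with $R\Gamma(\mathcal F)=0$ is zero. By (7), each $\mathcal Hom(\mathcal T,\mathcal G_b)$ has a two-term resolution by summands of free $\mathcal B$-modules. So the sheaf
$$\mathcal F_j=\mathcal Hom_{\mathcal B}(\mathcal Hom(\mathcal T,\mathcal I_j),\mathcal F)$$
has no cohomology after twisting by either of two consecutive powers of $L$. When fibers have dimension at most one, two such powers generate the derived category [12, Lemma 3.2.2]. So every $\mathcal F_j$ vanishes, and therefore so does $\mathcal F$.

Now let $V$ be a finitely generated $A^+$-module and put $\mathcal V=V\otimes^L_{A^+}\mathcal B$. Then $R\Gamma(\mathcal V)=V$. As $U$ has cohomological dimension at most one, the cohomology sheaves of $\mathcal V$ in degrees below $-1$ have vanishing $R\Gamma$, and hence vanish. For two such modules, adjunction gives
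$$\mathrm{Ext}^n_{A^+}(V,V')=\mathrm{Hom}(\mathcal V,\mathcal V'[n]).$$
The stalks of $\mathcal B$ have global dimension at most three, so this vanishes for $n>5$. Thus $A^+$ is a $T$-equivariant NCCR of $Y^+$.

*Higgsing*

The next step uses no symmetry. Let $f:Y'\to Y^+=\mathrm{Spec}\,S^+$ be any projective crepant birational morphism of Gorenstein canonical threefolds, and let $A^+=\mathrm{End}(M^+)$ be any NCCR. We look for a reflexive sheaf $\mathcal M$ on $Y'$ that gives an NCCR at every point.

The first candidate is $\mathcal M_0=(f^*M^+)^{\vee\vee}$. The algebra $A^+$ acts on it. The module $f_*\mathcal End\,\mathcal M_0$ is torsion free and agrees with the reflexive module $A^+$ in codimension one, so it equals $A^+$.

Moreover, $R^1f_*\mathcal End\,\mathcal M_0$ has finite support. To see this, localize at a prime of height two. Then $f$ becomes a partial resolution of a rational surface singularity, with closed fiber $F$. There is a map $\mathcal O^m\to\mathcal M_0$ with cokernel of finite length, so $H^1(\mathcal M_0)=0$. Every section on the complement of $F$ lies in $M^+$ and so extends. Together these facts give $H^1_F(\mathcal M_0)=0$, and duality gives $H^1(\mathcal M_0^\vee)=0$. The induced map $(\mathcal M_0^\vee)^m\to\mathcal End\,\mathcal M_0$ also has cokernel of finite length, so $H^1(\mathcal End\,\mathcal M_0)=0$.

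We must correct $\mathcal M_0$ along the finitely many fibers that contain a surface. Fix one, $F=f^{-1}(x)$, and a very ample bundle $\mathcal O(1)$ on $Y'$. For a coherent sheaf $\mathcal Q$ supported on $F$, define
$$\varphi_n(\mathcal Q)=\chi(\mathcal Q(n))-\chi(\mathcal Q(n-1)),\qquad n=0,1.$$
These integers are additive, and are unchanged if $\mathcal Q$ is altered at finitely many points. If the support is a curve, both are positive. If it has dimension two, then $\varphi_1>\varphi_0$.

Call a coherent subsheaf $\mathcal L$ of the rational sections of $\mathcal M_0$ a *lattice* if it agrees with $\mathcal M_0$ off $F$. Using any common sublattice $\mathcal L'$, set
$$\Phi_n(\mathcal L)=\varphi_n(\mathcal L/\mathcal L')-\varphi_n(\mathcal M_0/\mathcal L').$$
Passing to the reflexive hull does not decrease $\Phi_0$ or $\Phi_1$.

Both functions are bounded above. Take an integral surface $\Pi\in|\mathcal O(1)|$ that is not exceptional for $f$. A reflexive lattice restricts to a torsion-free sheaf on $\Pi$. The long exact cohomology sequence for an inclusion of such lattices gives
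$$\Phi_n(\mathcal L)=\text{const}-\dim\frac{H^0(\Pi\setminus F,\mathcal L(n)|_\Pi)}{H^0(\Pi,\mathcal L(n)|_\Pi)}-\dim H^1(\Pi,\mathcal L(n)|_\Pi).$$
Both dimensions are finite. The first is that of $H^1_x$ of a torsion-free module on the surface $f(\Pi)$. The second is finite because $\Pi\to f(\Pi)$ has only finitely many fibers of positive dimension.

We may therefore choose a reflexive lattice $\mathcal M$ that maximizes $(\Phi_0,\Phi_1)$ in lexicographic order. It is unique. For if $\mathcal M'$ is another, the identity
$$\Phi_n(\mathcal M+\mathcal M')+\Phi_n(\mathcal M\cap\mathcal M')=\Phi_n(\mathcal M)+\Phi_n(\mathcal M')$$
shows that $\mathcal M+\mathcal M'$ is a maximizer too. Its quotient by $\mathcal M$ then has finite support, so $\mathcal M'\subset\mathcal M$ by reflexivity, and conversely. Uniqueness makes $\mathcal M$ equivariant for any torus acting on $f$, $M^+$ and $\mathcal O(1)$. We make this choice at each of the special fibers and put $\mathcal E=\mathcal End\,\mathcal M$.

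The purpose of the maximization is to forbid endomorphisms with poles along $F$. Precisely, for every closed fiber $F$ and every finite set $\Xi$,
$$H^1_{F\setminus\Xi}(Y'\setminus\Xi,\mathcal E)=0. \tag{8}$$
If $\dim F\le1$, this follows from reflexivity. Otherwise, let $j$ be the inclusion of the complement of $F$. A nonzero class in (8) is a section of $j_*j^*\mathcal E/\mathcal E$ off $\Xi$, and it defines there a nonzero map
$$\mathcal M\longrightarrow j_*j^*\mathcal M/\mathcal M.$$
Its kernel and image determine lattices $\mathcal L_-\subset\mathcal M\subset\mathcal L_+$ such that $\mathcal M/\mathcal L_-$ and $\mathcal Q=\mathcal L_+/\mathcal M$ are isomorphic off $\Xi$. Hence
$$\Phi_n(\mathcal L_\pm)=\Phi_n(\mathcal M)\pm\varphi_n(\mathcal Q).$$
Maximality of $\Phi_0$ forces $\varphi_0(\mathcal Q)=0$. But $\mathcal Q$ has two-dimensional support, since $\mathcal M$ is reflexive. So $\varphi_1(\mathcal Q)>0$, and $\mathcal L_+$ exceeds the maximum. This contradiction proves (8).

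Now we compute $Rf_*\mathcal E$. For any closed point $x$, the Leray spectral sequence gives
$$0\to H^1_x(f_*\mathcal E)\to H^1_F(\mathcal E)\to H^0_x(R^1f_*\mathcal E)\to H^2_x(f_*\mathcal E).$$
The second group vanishes by (8), so the first does too. The torsion-free module $f_*\mathcal E$ agrees with $A^+$ off a finite set, and therefore equals $A^+$. The last group then vanishes, because $A^+$ is Cohen-Macaulay. Since $R^1f_*\mathcal E$ has finite support, it is zero.

For $R^2$, let $\mathcal E^D=R\mathcal Hom(\mathcal E,\mathcal O)$. Since $\mathcal E$ is reflexive and self-dual under the trace, there is a triangle
$$\mathcal E\to\mathcal E^D\to\mathcal Ext^1(\mathcal E,\mathcal O)[-1]. \tag{9}$$
The last term is supported on the finite set $\Xi$ where $\mathcal E$ is not Cohen-Macaulay. By local duality, the local cohomology of $\mathcal E^D$ at any closed point lies in degree three. So removing $\Xi$ does not change $H^1_F(\mathcal E^D)$, and this group vanishes by (8). Because $f$ is crepant,
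$$Rf_*\mathcal E^D=R\mathrm{Hom}(Rf_*\mathcal E,S^+). \tag{10}$$
Local duality on $Y^+$ now identifies $H^1_F(\mathcal E^D)$ with the dual of $(R^2f_*\mathcal E)_x$. We conclude that
$$Rf_*\mathcal E=A^+. \tag{11}$$
By (10) and (11), $Rf_*\mathcal E^D$ also lies in degree zero. Then (9) shows that $\mathcal Ext^1(\mathcal E,\mathcal O)$ has no sections. As its support is finite, it vanishes, and $\mathcal E$ is Cohen-Macaulay.

For the global dimension we adapt the indecomposability argument of Bridgeland, King and Reid [26]. Let $\mathcal S$ be a simple $\mathcal E$-module supported at a point. Put $\mathcal P=\Gamma(\mathcal S)\otimes^L_{A^+}\mathcal E$. This is a bounded complex of summands of free $\mathcal E$-modules, since $A^+$ has finite global dimension. By (11), $\mathcal P$ is nonzero, and the cone $\mathcal K$ of the natural map $\mathcal P\to\mathcal S$ has $R\Gamma(\mathcal K)=0$. Using the bimodule isomorphism $\mathcal E\cong\mathcal E^D$, we get
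$$R\mathrm{Hom}_{\mathcal E}(\mathcal K,\mathcal E)=R\mathrm{Hom}_{Y'}(\mathcal K,\mathcal O)=R\mathrm{Hom}_{S^+}(R\Gamma(\mathcal K),S^+)=0.$$
So the map $\mathcal K\to\mathcal P[1]$ vanishes, and $\mathcal S\cong\mathcal P\oplus\mathcal K$. A simple module is indecomposable, so $\mathcal S\cong\mathcal P$. Every simple module thus has finite projective dimension, which is three by the Auslander-Buchsbaum formula. We have proved the following.

> *Let $f:Y'\to Y^+$ be a projective crepant birational morphism of Gorenstein canonical threefolds, with $Y^+$ affine, and let $A^+$ be an NCCR of $Y^+$. Then there is a reflexive sheaf $\mathcal M$ on $Y'$ that gives an NCCR of every affine open subset and satisfies $Rf_*\mathcal End\,\mathcal M=A^+$.*

Apply this to (5) and restrict to $Y\subset Y'$. The result is a $T$-equivariant NCCR $A=\mathrm{End}_S(M)$. So (c) implies (a), and **the conditions (a), (b) and (c) are equivalent.**

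*The Superpotential*

Keep one copy, up to shift of grading, of each indecomposable graded summand $M_1,\dots,M_n$ of $M$. Let $r_i$ be the rank of $M_i$. The arrows $a:i\to j$ of the quiver are a homogeneous basis of the irreducible maps $M_i\to M_j$.

The algebra $A$ is Calabi-Yau of dimension three [27]. In particular, $\mathrm{Ext}^k$ and $\mathrm{Ext}^{3-k}$ between the simple modules at the apex are dual, with a shift by the weight of $\Omega$. Van den Bergh proved that a complete algebra of this kind is the completed path algebra modulo the closed ideal $I$ generated by the derivatives $\partial_aW$ of a formal superpotential [28]. Here $W$ begins at cubic order. We need it to be homogeneous and polynomial.

After a change of variables, the arrows represent our homogeneous generators, so $I$ is $T$-invariant. Let $\mathfrak m$ be the ideal of arrows, and let $W_\mu$ be the part of $W$ of weight $\mu$. Then $\partial_aW_\mu\in I$. The element $\sum a\,\partial_aW_\mu=\sum\partial_aW_\mu\,a$ defines a class of weight $\mu$ in
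$$(\mathfrak mI\cap I\mathfrak m)/(I^2+\mathfrak mI\mathfrak m).$$
This space is $\mathrm{Tor}_3$ of the simple modules, so it has only the weight of $\Omega$. For any other $\mu$ the class vanishes, and removing the first arrow gives $\partial_aW_\mu\in\mathfrak mI+I\mathfrak m$. By Nakayama's lemma these terms may be dropped. So $W$ has the weight of $\Omega$, and in particular has R-charge 2.

If all cycles have positive charge, $W$ is already polynomial. In general, $A$ is finite over $S$, so there is an $\ell\ge2$ such that paths of length at least $\ell$ and charge at most 2 vanish in $A$. By averaging, a cycle of charge 2 and length $k\ge2\ell$ contains such a path of length $\ell$. So the terms of length $k$ in $W$ are cyclically equivalent to $\sum g_a\partial_aW$, with $g_a\in\mathfrak m^{k-\ell}$ of the same weight as $a$. The substitution $a\to a-g_a$ removes them, up to terms of length at least $2(k-\ell)+1>k$. Repeating this for $k=2\ell,2\ell+1,\dots$ converges and leaves a polynomial.

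Our gauge theory has gauge group
$$SU(Nr_1)\times\dots\times SU(Nr_n), \tag{12}$$
a bifundamental or adjoint chiral field for each arrow, and superpotential $\mathrm{Tr}\,W$.

Its vacua describe branes on $Y$. Near the origin of field space, solutions of the F-term equations are the same as representations of $A$. The locus where the two schemes differ is closed, and is invariant under $T$ and $\prod GL(Nr_i)$. Every representation of $A$ has the origin in its orbit closure, because traces of positively charged cycles scale to zero and the other cycles are nilpotent. So the representations of $A$ form the connected component of the origin among the solutions. Away from the apex, $A$ is a bundle of matrix algebras, with one simple module of dimension vector $r=(r_i)$ at each point. The mesonic vacua supported there are therefore the configurations of $N$ points on the cone.

This leads to the extension of the conjecture of [1]. *If $X_5$ has a continuous flavor symmetry and satisfies (c), then the theory (12) has a fixed point that is dual to Type IIB string theory on $AdS_5\times X_5$ with $N$ units of flux.* We turn to the tests of this conjecture.

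*Anomalies And Central Charge*

The comparison of $a$ with the volume through the Hilbert series of an NCCR is due to Eager [29], building on [21]. We give a short derivation, which also produces the R-charges and shows that they maximize $a$.

Let $\xi'$ be a trial Reeb vector, meaning a generator of $T$ that grades $S$ positively and gives $\Omega$ charge 2. It assigns charges $R_a$ to the arrows, up to shifts $R_a\to R_a+c_j-c_i$. Define
$$H_{ij}(s)=\sum_R e^{-sR}\dim\mathrm{Hom}(M_i,M_j)_R.$$
By Calabi-Yau duality, the minimal resolutions of the simple modules have one reversed relation of charge $2-R_a$ for each arrow, and one last term of charge 2 for each node. Their Euler characteristic gives $C(s)\,e^{-s}H(s)=1$, with
$$C(s)=2\sinh s-\sum_a\big(e^{s(1-R_a)}e_a-e^{-s(1-R_a)}e_a^T\big)=\sum_kC_ks^k.$$
Here $e_a$ is the matrix unit in position $(i,j)$. The matrix $C_k$ is symmetric for odd $k$ and antisymmetric for even $k$.

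Suppose first that $\xi'$ generates a $\mathbf C^*$, and let $\rho$ be the charge of one unit of its grading. The quotient of $Y\setminus0$ is a Fano orbifold surface. It has an ample class $\lambda$ defined by the grading, and its first Chern class is $2\lambda/\rho$. The $M_i$ are vector bundles on it. A shift $c_i$ twists $M_i$ by a real multiple of $\lambda$, and we fix the shifts by requiring $c_1(M_i)\cdot\lambda=0$.

In large degree $k$, the coefficients of $H_{ij}$ are given by the orbifold Riemann-Roch formula. Twisted sectors contribute polynomials times $\zeta^k$, with $\zeta\ne1$ a root of unity, and produce no pole at $s=0$. The untwisted sector contributes $r_ir_j$ times the result for the trivial bundle, plus $\mathrm{ch}_2(M_i^\vee\otimes M_j)$. Summing over $k$ gives
$$e^{-s}H(s)=\frac{\kappa\,rr^T}{s^3}+\frac Ks+K'+O(s),\qquad\kappa=\frac{27\,\mathrm{Vol}(\xi')}{8\pi^3}. \tag{13}$$
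The factor $e^{-s}$ cancels the double pole, and the value of $\kappa$ is the volume formula of [21]. The matrix $K$ is symmetric. For $y\cdot r=0$,
$$y^TKy=-\frac1\rho\Big(\sum_iy_i\,c_1(M_i)\Big)^2\ge0 \tag{14}$$
by the Hodge index theorem. The Laurent coefficients of $H$ are continuous in $\xi'$. So are the shifts, which are determined by the absence of a double pole. Hence (13), the symmetry of $K$ and the inequality in (14) hold for irrational $\xi'$ as well.

Expanding $Ce^{-s}H=1$ in powers of $s$, we find
$$C_0r=0,\qquad C_1r=0,\qquad\kappa\,C_2rr^T+C_0K=0,\qquad\kappa\,C_3rr^T+C_1K+C_0K'=1. \tag{15}$$
The first equation says that each gauge group has as many fundamentals as antifundamentals. The second reads
$$r_i+\frac12\sum_{a:i\to j}r_j(R_a-1)+\frac12\sum_{a:j\to i}r_j(R_a-1)=0.$$
This is the vanishing of the exact beta functions. It implies $\mathrm{Tr}\,R=0$, and so $a=c$, at order $N^2$.

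Multiplying the last equation of (15) on the left by $r^T$ gives $\kappa\,r^TC_3r=1$. Hence, at order $N^2$,
$$\mathrm{Tr}\,R^3=N^2\Big(\sum_ir_i^2+\sum_{a:i\to j}r_ir_j(R_a-1)^3\Big)=3N^2\,r^TC_3r=\frac{3N^2}\kappa,$$
and
$$a=\frac9{32}\mathrm{Tr}\,R^3=\frac{\pi^3N^2}{4\,\mathrm{Vol}(\xi')}. \tag{16}$$
At $\xi'=\xi$ this is the supergravity value [30].

*Comparison With $a$-Maximization*

The superconformal R-symmetry must locally maximize $a$ [31]. It can mix with $T$, and with the baryonic symmetries, which have charges $B_a=q_j/r_j-q_i/r_i$. Such a symmetry is trivial if $q\propto r$, and is anomaly free exactly when $C_0q=0$. From the definitions and $C_1r=0$,
$$\mathrm{Tr}\,R^2B=2N^2\,q^TC_2r,\qquad\mathrm{Tr}\,RB^2=-N^2\,q^TC_1q.$$
For $C_0q=0$, the first trace vanishes by the third equation of (15).

For the second, put $y=C_1q$, so that $y\cdot r=0$. The last equation of (15) gives
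$$q=Ky+\kappa\,(q^TC_3r)\,r. \tag{17}$$
Therefore $q^TC_1q=y^TKy\ge0$. If it vanishes, semidefiniteness forces $Ky\propto r$, and so $q\propto r$. Thus $\mathrm{Tr}\,RB^2<0$ for every nontrivial anomaly-free $B$.

For each $\xi'$, then, our charges are a strict local maximum in the baryonic directions, with value (16). The Reeb vector $\xi$ of the Einstein metric minimizes $\mathrm{Vol}(\xi')$ [21]. So the charges at $\xi$ locally maximize $a$ under mixing with both kinds of symmetry.

*Counting Of Baryonic Symmetries*

The third equation of (15) shows that $K$ maps $r^\perp$ into $\ker C_0$. By (17), this map is onto modulo $r$. So the number of anomaly-free baryonic symmetries is the rank of the quadratic form (14), which we may compute for rational $\xi'$.

Because $A$ has finite global dimension, every line bundle on the orbifold has a finite resolution by twists of the $M_i$. Line bundles span the second cohomology of a Fano orbifold. Hence the classes $\sum y_ic_1(M_i)$ with $y\cdot r=0$ span $\lambda^\perp$, which has dimension $b_2(X_5)$ by the Gysin sequence. We obtain
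$$\dim\ker C_0=1+b_2(X_5).$$
There are thus $b_2(X_5)$ baryonic symmetries, matching the gauge fields that come from the Ramond-Ramond four-form. Equally, $1+b_2(X_5)$ combinations of theta angles cannot be removed by baryonic rotations. This matches the Type IIB coupling together with the periods of the $B$-fields. For $T^{1,1}$ these are the two moduli identified in [1].

*An Example*

Raising one exponent in the equation of the conifold gives
$$z_1^2+z_2^2+z_3^2=w^3. \tag{18}$$
The link is a five-sphere, and it has a Sasaki-Einstein metric [20]. Give $z_k$ degree 3 and $w$ degree 2. Then $\Omega$ has degree 5, and the R-charge is $2/5$ times the degree.

Let $G$ rotate $z_1$ and $z_2$. Then $Z=\mathbf C^2$ and $\Delta$ is the cusp $z_3^2=w^3$, so (18) has no NCCR, as is known [32]. Now divide by the $\mathbf Z_5$ defined by the degree. It acts freely on the link and preserves $\Omega$. The quotient surface becomes $\mathbf C^2/\mathbf Z_5$, and $\Delta$ meets the exceptional curve of weight $\frac15(3,2)$ transversely. So the quotient satisfies (c).

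In this case it is quickest to find the modules directly. Let $\tilde S$ be the ring (18). Using the Pauli matrices, put $\mathbf z=\sum z_k\sigma_k$ and $\tau=\mathbf z/w$, so that $\tau^2=w$. Define
$$V=\tilde S^2+\tau\tilde S^2,$$
with generators in degrees 1 and 2. Let $\alpha:\tilde S^2\to V$ be the inclusion, and let $\beta:V\to\tilde S^2$ be multiplication by $w$. By Knörrer's classification [33], $V$ is the only non-free indecomposable Cohen-Macaulay module up to shift. The irreducible maps are $\alpha$, $\beta$ and $\tau$, all of degree one, and they satisfy
$$\tau^2=\alpha\beta=w,\qquad\beta\alpha=w,\qquad\beta\tau\alpha=\mathbf z. \tag{19}$$

The syzygy of $V$ is $V(-3)$. Modulo maps through free modules, its endomorphisms have basis $1,\tau$. Hence the $\mathbf Z_5$-invariant part of $\mathrm{Ext}^1(V(i),V(j))$ is nonzero exactly when $j-i\equiv\pm2\pmod5$. This is the pentagon familiar from the equivariant modules of the plane cusp [34]. It follows that
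$$\tilde S\oplus\tilde S(1)\oplus\dots\oplus\tilde S(4)\oplus V\oplus V(1)$$
has no self-extensions, while every other indecomposable has extensions with it in both directions. Such a cluster tilting module gives an NCCR [35].

Label the summands $0,\dots,4,P,P'$. The gauge group is $SU(N)^5\times SU(2N)^2$. The fields are the compositions of $\alpha,\beta,\tau$ that contain no $\tau^2$ and pass through no other summand:

| field | map | arrow | $SU(2)$ | $R$ |
|---|---|---|---|---|
| $h$ | $\tau$ | $P\to P'$ | **1** | 2/5 |
| $a,\ a'$ | $\alpha$ | $4\to P,\ \ 0\to P'$ | **2** | 2/5 |
| $b,\ b'$ | $\beta$ | $P\to1,\ \ P'\to2$ | **2** | 2/5 |
| $c$ | $\tau\alpha$ | $3\to P$ | **2** | 4/5 |
| $d$ | $\beta\tau$ | $P'\to3$ | **2** | 4/5 |
| $w_1,w_2,w_3$ | $w$ | $1\to3,\ \ 2\to4,\ \ 3\to0$ | **1** | 4/5 |
| $x,\ x'$ | $\mathbf z$ | $1\to4,\ \ 2\to0$ | **3** | 6/5 |

None is redundant. A decomposable map of degree two or three would have to begin or end with an arrow of degree one, and the endpoints exclude this. The superpotential is
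$$W=\mathrm{Tr}\,\big(x\,b\,a+x'b'a'+d\,h\,c-w_1\,b\,c-w_2\,b'h\,a-w_3\,d\,a'\big).$$
The trace includes the $SU(2)$ indices, in which $x$ and $x'$ are traceless.

Every F-term equation holds by (19). For instance, $\partial_hW=cd-aw_2b'$ evaluates to $w^2-w^2$. All of them except $\partial_{w_2}W$ have linearly independent quadratic parts. That one has degree three, and is not a consequence of the degree-two relations, which involve only $ba$ and $b'a'$. So the F-terms are independent minimal relations. By Calabi-Yau duality there are as many minimal relations as arrows, so there are no others.

From the table,
$$\frac{\mathrm{Tr}\,R^3}{N^2}=13+20\Big(-\frac35\Big)^3+11\Big(-\frac15\Big)^3+6\Big(\frac15\Big)^3=\frac{216}{25},$$
so the central charge is $243N^2/100$. Independently, the Hilbert series of (18) is $(1-q^6)/\big((1-q^3)^3(1-q^2)\big)$, with $q=e^{-2s/5}$. For the quotient it gives $\kappa=25/72$ and $\mathrm{Vol}(X_5)=25\pi^3/243$, in agreement with (16).

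## 4. Extensions to Other Singularities

The example belongs to an infinite family. For coprime $p,q\ge2$ with $p<2q$ and $q<2p$, the link of $uv=z^p+w^q$ is a Sasaki-Einstein five-sphere [16], and (c) fails. If $p+q$ is odd, let $\mathbf Z_{p+q}$ act on $(u,v,z,w)$ with weights $(k,k,q,p)$, where $2k\equiv pq \pmod{p+q}$. The action is free on the link and preserves $\Omega$. On the quotient, $\Delta$ is transverse to the exceptional curve of weight $(q,p)/(p+q)$. So each of these quotients has a quiver gauge theory that passes the tests above.

The proof that (a), (b) and (c) are equivalent used neither the metric nor the smoothness of $X_5$. It holds for every Gorenstein canonical affine threefold with an effective action of a torus of rank at least two that grades its ring positively, whether or not the singularity is isolated.

The Higgsing result requires no torus. It gives an NCCR for each singularity on any projective crepant partial resolution of $\mathbf C^3/\Gamma$, including for nonabelian $\Gamma$.

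It also has a consequence when $Y'$ is smooth, so that $\mathcal M$ is a vector bundle. We showed that every simple $\mathcal E$-module is built from $\mathcal E$. Hence no nonzero bounded coherent complex of $\mathcal E$-modules has vanishing $R\Gamma$, and by (11), $\mathcal M$ is a tilting bundle. So every NCCR of a threefold is the endomorphism algebra of a tilting bundle on every projective crepant resolution. This was known for dimer algebras [8] and for skew group algebras [36].

Two cases remain open. One is a manifold $X_5$ with no continuous flavor symmetry, for which we have no general choice of $Y^+$. The other is a cone such as (18), where $\Delta$ has a cusp. There we have shown that no NCCR exists, so a dual field theory must be found by other means.
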